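# The approximability of connected cake cutting

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study how well a cake can be divided into connected pieces in polynomial time, for agents with additive valuations. For every $\alpha<\sqrt2$, finding a division that is envy-free up to a factor $\alpha$ is PPAD-complete. So is finding a division whose additive envy is below a fixed positive constant. Hence envy-freeness has no polynomial-time approximation scheme unless PPAD $\subseteq$ FP. For welfare, we determine the approximation exponent of every negative power mean. In particular, egalitarian welfare has a randomized $O(\sqrt n)$-approximation and is NP-hard to approximate within $n^{1/2-\varepsilon}$. For the $\rho$-mean with $\rho\downarrow0$, the best ratio is $\rho^{-1/2+o(1)}$.

## 1. Introduction

The cake is $[0,1]$. Each of $n$ agents has a nonnegative, additive, non-atomic valuation $v_i$ with $v_i([0,1])=1$. A *division* cuts the cake into $n$ intervals, called *pieces*, and gives one piece $X_i$ to each agent $i$.

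A division is *$\alpha$-envy-free* if $v_i(X_j)\le\alpha v_i(X_i)$ for all $i,j$. Its *additive envy* is $\max_{i,j}(v_i(X_j)-v_i(X_i))$. Its *$\rho$-mean welfare* is
$$W_\rho=\Big(\frac1n\sum_i v_i(X_i)^\rho\Big)^{1/\rho}.$$
The limits $\rho=0$ and $\rho=-\infty$ are Nash welfare and egalitarian (max-min) welfare. For $\rho\le0$, welfare is zero if some agent has value zero. Finite $\rho$ is a fixed rational number.

Our hardness results use explicit rational piecewise-constant densities. Our algorithms use only the standard cut and evaluation queries.

### Previous results

**Envy.** Envy-free divisions always exist [15]. Arunachaleswaran, Barman, Kumar and Rathi [1] compute a $(2+o(1))$-envy-free division in polynomial time and ask for hardness results. Goldberg, Hollender and Suksompong [10] obtain additive envy $1/3$, and Barman and Kulkarni [3] obtain $1/4+o(1)$.

Kawase, Roy and Sanpui [11] recently proved PPAD-completeness for additive envy $\Theta(n^{-4})$. They note that their hard instances admit an approximation scheme. Mackenzie and Suzuki [12] proved PPAD-completeness for each fixed $n\ge13$, with succinct valuations and the tolerance written in binary. Neither result rules out any constant tolerance.

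**Welfare.** Aumann, Dombb and Hassidim [2] showed that egalitarian welfare is NP-hard to approximate within any factor below 2. A proportional division, which gives everyone at least $1/n$ [5], is a trivial $n$-approximation. Whether there is any nontrivial approximation is asked in [1], along with the case of finite $\rho<0$.

That paper also proves that Nash welfare is APX-hard and $(3+o(1))$-approximable. For $\rho\in(0,1]$ it gives the ratio $(2+o(1))^{1/\rho}$, and it asks about the gap between these two ratios as $\rho\to0$.

### New results

**Theorem 1 (envy).**

(a) For every rational $\alpha$ with $1\le\alpha<\sqrt2$, finding an $\alpha$-envy-free division is PPAD-complete.

(b) Finding a division with additive envy at most $10^{-11}$ is PPAD-complete.

(c) A 2-envy-free division with additive envy at most $1/4$ can be found in polynomial time with $O(n^2)$ queries.

In (a) and (b), the number of breakpoints of each density is bounded by an absolute constant. Part (c) removes the $o(1)$ terms from [1, 3] by a short argument that we also need for welfare.

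**Theorem 2 (welfare).** For every $\varepsilon>0$, maximizing $W_\rho$ has the following approximability.

| Exponent | Ratio in randomized polynomial time | NP-hard ratio |
|---|---|---|
| $-\infty\le\rho\le-2$ | $O(\sqrt n)$ | $n^{1/2-\varepsilon}$ |
| $\rho=-p$, $0<p<2$ | $O_p(n^{p/(p+2)})$ | $n^{p/(p+2)-\varepsilon}$ |
| $0<\rho\le1$ | $O(\rho^{-1/2})$ | $\rho^{-1/2+\varepsilon}$, for $\rho\le\rho_0(\varepsilon)$ |

All three exponents are therefore optimal unless NP = RP. The constant ratio for Nash welfare is isolated: the best ratio is polynomial in $n$ for every $\rho<0$, and it is unbounded as $\rho\downarrow0$.

## 2. Inserting an agent

Given a partition, call a piece a *favourite* of agent $i$ if it maximizes $v_i$ among the pieces.

**Lemma 3.** Suppose the cake is divided among $k\ge1$ agents and another agent arrives. With one more cut we can divide it among all $k+1$ agents so that the following hold, where favourites refer to the old partition.

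- Two agents share an old piece that is a favourite of both. Each weakly prefers her own part to the other part.
- Every other agent keeps her piece or receives a favourite.

*Proof.* The agent without a piece points to a favourite. If it is also a favourite of its owner, the two share it by cut-and-choose and we stop. Otherwise she takes it, and its former owner becomes the agent without a piece. Each eviction increases the number of pieces that are favourites of their owners, so there are at most $k$ evictions. ∎

*Proof of Theorem 1(c).* Give the cake to one agent and insert the others in turn. An agent who receives a whole favourite has no envy. An agent who shares a favourite of value $m$ receives at least $m/2$ and does not envy her partner. She values every other piece at most $\min(m,1-m)$. Her envy is thus at most a factor 2, and at most $\min(m,1-m)-m/2\le1/4$ additively. The envy of an agent who keeps her piece does not increase. Each insertion needs $O(n)$ queries. ∎

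## 3. Hardness of approximate envy-freeness

Exact envy-free division with piecewise-constant densities is in PPAD ([9]; see also [11]). It remains to prove hardness.

### 3.1 The source problem

A Pure-Circuit instance consists of variables and gates. Each gate involves three distinct variables, and each variable is the output of exactly one gate. A solution assigns $0$, $1$ or $\bot$ to every variable, subject to the following conditions.

- A NOR gate has two inputs and one output. If both inputs are 0, the output is 1. If some input is 1, the output is 0.
- A PURIFY gate has one input and two outputs. At least one output is not $\bot$. If the input is not $\bot$, both outputs equal it.

Deligkas, Fearnley, Hollender and Melissourgos [4] proved that finding a solution is PPAD-complete.

We use a version with one kind of gate. A *network* consists of *units* and directed *wires* between distinct units. Each unit has one or two incoming wires and at most two outgoing wires. Its outgoing wires have distinct *ranks* in $\{1,2\}$. A solution assigns $0$, $1$ or $\bot$ to the wires so that, at every unit:

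- **(N1)** If all incoming wires are 0, all outgoing wires are 1.
- **(N2)** If some incoming wire is 1, all outgoing wires are 0.
- **(N3)** If there are two outgoing wires, at least one is not $\bot$.

Solving a network is PPAD-hard. First replace multiple uses of a Pure-Circuit variable by the leaves of a tree of PURIFY gates. Then represent each variable by a wire, each NOR gate by one unit, and each PURIFY gate by two units in series. Send unused variables to units with no outgoing wires.

### 3.2 The construction

Fix a rational $w$ with $\alpha<w<2/\alpha$. This is the only use of $\alpha<\sqrt2$. Set
$$q=28,\qquad Y=22q,\qquad M=2^{14}.$$
Fix an $M\times M$ matrix $\chi$ with entries in $\{0,1\}$ and no constant $q\times q$ submatrix. It exists by Erdős's argument [6]: in a random matrix, the expected number of such submatrices is $\binom Mq^2 2^{1-q^2}\le2/(q!)^2<1$. The matrix has constant size and satisfies:

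**(R)** For any $q$ rows and any $b\in\{0,1\}$, all but fewer than $q$ columns contain $b$ in one of those rows. The same holds with rows and columns exchanged.

We describe unnormalized valuations on a long interval. Rescaling the cake and the valuations does not affect multiplicative envy.

**Rooms.** The cake is a sequence of intervals called *rooms*, each with its own coordinates. Between consecutive rooms is an interval called a *wall*. Each wall has two *wall agents*, who value it uniformly and value nothing else.

**Spans.** The *block* at an integer $a$ is $[a-\frac14,a+\frac14]$. For integers $a<b$, the *span* $\langle a,b\rangle$ is the interval $[a-\frac14,b+\frac14]$. It has an end block at each of $a$ and $b$, and its *core* is $[a+\frac14,b-\frac14]$.

Every non-wall agent has a family of disjoint spans, each *heavy* or *light*. She values each end block of a heavy span at 1 and each end block of a light span at $w/2$, uniformly within the block. She values nothing else.

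**Tracks.** Each unit has a room $[0,20M+20]$, called its *track*. For each *position* $k=1,\dots,M$, the track contains the following spans, with coordinates relative to $20k$.

| Spans | Type | Used by |
|---|---|---|
| $A_k^0=\langle-2,-1\rangle$, $A_k^1=\langle1,2\rangle$ | light | incoming messengers |
| $S_k=\langle-2,2\rangle$ | light | residents |
| $T_k=\langle-5,5\rangle$ | heavy | residents |
| $G_k=\langle6,14\rangle$ | heavy | guards |
| $L_k^1=\langle3,13\rangle$, $L_k^2=\langle4,12\rangle$ | heavy | outgoing messengers |
| $R_k^1=\langle7,17\rangle$, $R_k^2=\langle8,16\rangle$ | heavy | outgoing messengers |

**Agents.**

- Each unit has $M-6q$ *residents*, numbered from 1. For every $k$, resident $i$ has the span $T_k$ if $\chi(i,k)=1$, and $S_k$ otherwise.
- Each unit has two *guards* for every $k$, whose only heavy span is $G_k$. The unit also has $M$ *side rooms*. Each side room contains $2M$ disjoint light spans, one for each guard of the unit.
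- Each wire has $Y$ *messengers*, numbered from 1. Let the wire have rank $r$. In the source track, for every odd $k$, messenger $i$ has $L_k^r$ if $\chi(i,k)=0$, and $R_k^r$ otherwise. In the target track, for every $k$, she has $A_k^{\chi(i,k)}$.

The idea is that a track has slightly fewer residents than positions. If few messengers arrive, the track is short of cuts. Almost all residents then insist on spans $T_k$, which drives the outgoing messengers away. If many messengers arrive, some residents are crowded out. They tolerate this only if almost every $S_k$ is cut, and those cuts attract the outgoing messengers. The guards prevent the outgoing messengers from making up a shortage of cuts themselves.

### 3.3 Basic properties

Fix an $\alpha$-envy-free division. Every agent has positive value, so all pieces have positive length. We use the following terms.

- A piece *meets* an interval if their intersection has positive length.
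- A span is *cut* if its interior contains a cut, and *uncut* otherwise.
- An agent *holds* one of her spans if her piece meets both of its end blocks. Her piece then contains the core.
- A non-wall agent is *idle* if she holds none of her spans.

Two spans *conflict* if their cores overlap in positive length. Conflicting spans cannot be held by different agents. From the coordinates:

- Every span conflicts with itself.
- The five spans $G_k,L_k^1,L_k^2,R_k^1,R_k^2$ conflict pairwise.
- $S_k$ and $T_k$ conflict with each other and with both $A_k^0$ and $A_k^1$.
- $L_k^r$ conflicts with $T_k$, and $R_k^r$ conflicts with $T_{k+1}$.

Both agents of a wall have positive value, so every wall contains a cut in its interior. Hence the piece of a non-wall agent meets exactly one room, and she has a span there. We say that she *lives* in that room. At most one agent of each adjacent wall has a piece meeting the room. Therefore
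$$\#\{\text{cuts inside a room}\}\le\#\{\text{non-wall agents living there}\}+1.\tag{1}$$

**Lemma 4.** Every $G_k$ is cut, and every non-wall agent satisfies:

- **(E1)** If she is idle, all her spans are cut.
- **(E2)** If one of her heavy spans is uncut, she holds a heavy span.

*Proof.* Suppose that her piece meets at most one of her spans. If she is idle, her value is at most 1, whereas a piece containing one of her spans is worth at least $w>\alpha$. This gives (E1). If she holds no heavy span, her value is at most $w$, whereas a piece containing a heavy span is worth at least $2>\alpha w$. This gives (E2).

The supposition holds for guards, whose spans lie in distinct rooms. The two guards of $G_k$ cannot both hold it, so $G_k$ is cut by (E2). Any two spans of a resident or messenger are separated by a wall or by some $G_k$. So the supposition holds for these agents too. ∎

**Lemma 5.** Each unit has at most three idle guards, and its track contains at most $2M+4Y$ cuts. Each wire has fewer than $q$ idle messengers.

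*Proof.* By (1), the side rooms of a unit contain at most $2M+M$ cuts in total. By (E1), each idle guard accounts for $M$ of them, and different guards account for different cuts. So at most three guards are idle.

The agents living in a track are its $M-6q$ residents, at most $M$ guards holding spans $G_k$, at most three idle guards, and at most $4Y$ messengers. The bound on cuts follows from (1).

Suppose $q$ messengers of a wire are idle. By (R) and (E1), both $A_k^0$ and $A_k^1$ are cut at more than $M-2q$ positions of the target track. Together with the cuts in the $G_k$, this gives more than $3M-4q>2M+4Y$ cuts, a contradiction. ∎

### 3.4 Decoding

For a wire $e$, let $y_e$ be the number of its messengers who hold no heavy span. Give $e$ the value 0 if $y_e<q$, the value 1 if $y_e\ge15q$, and the value $\bot$ otherwise.

By (R) and (E2), we have the following criterion for a wire of rank $r$.

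**(Z)** If, in its source track, $L_k^r$ is uncut for $q$ odd values of $k$, or $R_k^r$ is uncut for $q$ odd values of $k$, then the wire has value 0.

We now verify the network conditions at an arbitrary unit.

**Proof of (N1).** Suppose all incoming wires are 0. The agents living in the track are:

- $M-6q$ residents;
- at most $M$ guards and outgoing messengers who hold heavy spans, since at most one does so at each position;
- at most three idle guards;
- at most $2q$ idle outgoing messengers;
- at most $2q$ incoming messengers.

By (1), the track has at most $2M-2q+4\le2M-q$ cuts. The $2M$ spans $T_k,G_k$ are pairwise disjoint, and every $G_k$ is cut. Hence at least $q$ spans $T_k$ are uncut.

By (R), all but fewer than $q$ residents have one of these as a heavy span. By (E2), residents therefore hold at least $M-7q$ of the spans $T_k$.

An outgoing messenger holding a heavy span at an odd position $k$ prevents $T_k$ or $T_{k+1}$ from being held. There is at most one such messenger for each odd $k$, and the pairs $\{k,k+1\}$ are disjoint. So at most $7q$ outgoing messengers hold heavy spans. Every outgoing wire has $y_e\ge Y-7q=15q$.

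**Proof of (N2).** Suppose an incoming wire is 1. By Lemma 5, at least $14q$ of its messengers hold light spans in the track. At most two do so at each position, so they occupy at least $7q$ positions.

No resident holds a span at those positions, and at most one resident does so at any other position. Hence at least $(M-6q)-(M-7q)=q$ residents are idle. By (R) and (E1), at least $M-q$ spans $S_k$ are cut.

Mark one cut in each $G_k$ and one in each cut span $S_k$. At least $2M-q$ cuts are marked. By Lemma 5, at most $4Y+q$ cuts of the track are unmarked.

By (1), at least $2M-q-1$ agents live in the track. Subtracting residents, messengers and idle guards, the number of guards holding spans $G_k$ is at least
$$(2M-q-1)-(M-6q)-4Y-3\ge M-4Y.$$

Call an odd $k$ *good* if:

- both $S_k$ and $S_{k+1}$ are cut;
- the smallest interval containing both has no unmarked cut;
- a guard holds $G_k$.

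These intervals are disjoint for distinct odd $k$. So the number of good $k$ is at least
$$M/2-q-(4Y+q)-4Y\ge2q.$$

For a good $k$, the marked cuts $x\in S_k$, $z\in G_k$ and $x'\in S_{k+1}$ are consecutive. The guard's piece contains the core of $G_k$, so it is $[x,z]$ or $[z,x']$. Use coordinates relative to $20k$.

- In the first case the piece contains $[2.25,13.75]$, and hence both $L_k^1$ and $L_k^2$.
- In the second case it contains $[6.25,17.75]$, and hence both $R_k^1$ and $R_k^2$.

One case occurs at least $q$ times. By (Z), every outgoing wire is 0.

**Proof of (N3).** Suppose the outgoing wire of rank 1 does not have value 1. Then more than $7q$ of its messengers hold heavy spans, at distinct odd positions. At least $q$ of these spans are of the form $L_k^1$, or at least $q$ are of the form $R_k^1$. The core of $L_k^1$ contains $L_k^2$, and the core of $R_k^1$ contains $R_k^2$. By (Z), the wire of rank 2 has value 0.

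The construction and the decoding take polynomial time. This proves Theorem 1(a). ∎

### 3.5 Constant additive envy

Use the construction with $\alpha=4/3$ and $w=7/5$, and normalize the valuations. Count each wall as a block. Before normalization, a non-wall agent's total value is at most $3M$, and each of her blocks is worth at least $1/2$. So every agent now values each of her blocks at least $1/(6M)$. Each block is valued by at most $M+2Y\le2M$ agents.

Take a division with additive envy at most $\varepsilon_0=1/(100M^2)$, which exceeds $10^{-11}$. Let $Z$ be the set of agents with value zero.

A member of $Z$ values every piece at most $\varepsilon_0$, so at least $16M$ pieces meet each of her blocks. All but two of these pieces lie inside the block. All but $2M$ of the pieces inside it belong to members of $Z$. The members of $Z$ together value at least $|Z|/(2M)$ distinct blocks. Hence
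$$|Z|\ge\frac{|Z|}{2M}(14M-2),$$
which forces $Z=\emptyset$.

Consequently at most $2M+2\le3M$ pieces meet any block. Every agent's favourite piece is thus worth at least $1/(18M^2)\ge4\varepsilon_0$, and her own piece is worth at least $3/4$ of her favourite. The division is $4/3$-envy-free, so it decodes to a solution of the network. This proves Theorem 1(b). ∎

## 4. Welfare algorithms

We round a linear program by giving each agent a $1/c$ fraction of a randomly chosen interval. Independent choices can fail with probability of order $1/c$ per agent. One step of correlated resampling reduces this to $O(1/c^2)$, which yields all three upper bounds.

Disjoint intervals can always be extended to cover the cake without lowering any value. Let OPT be the optimal welfare. Proportionality gives $\mathrm{OPT}\ge1/n$.

### 4.1 The linear program

Each agent divides $[0,1)$ into $g$ half-open intervals of equal value to her. Her *list* consists of all nonempty unions of consecutive such intervals. When $\rho>0$, it also contains the empty interval.

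For a suitable $g=\mathrm{poly}(n)$, some choice of disjoint list intervals has welfare at least $\mathrm{OPT}/4$. Indeed, any piece of value $v\ge4/g$ contains a list interval of value at least $v/2$, and smaller pieces are handled as follows.

- If $\rho=-\infty$, every optimal piece has value at least $1/n$. Take $g=4n$.
- If $\rho=-p<0$, every optimal piece has value at least $n^{-1-1/p}$. Take $g\ge4n^{1+1/p}$.
- If $\rho>0$, take $g\ge4n(2/\rho)^{1/\rho}$. Optimal pieces worth less than $4/g$ contribute at most a $\rho/2$ fraction of $\sum_i v_i(X_i)^\rho$. Discarding them multiplies welfare by at least $(1-\rho/2)^{1/\rho}\ge1/2$.

We use a Sherali–Adams lift [14] of the natural relaxation. Its nonnegative variables are $x_i(I)$ and $x_{ij}(I,J)=x_{ji}(J,I)$, for distinct agents $i,j$ and intervals $I,J$ in their respective lists. The constraints are
$$\sum_I x_i(I)=1,\qquad\sum_J x_{ij}(I,J)=x_i(I),$$
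$$\sum_{j\ne i}\sum_{J\ni t}x_{ij}(I,J)\le x_i(I)\,\mathbf 1[t\notin I]\qquad\text{for all }i,I,t.\tag{2}$$
It suffices to impose (2) when $t$ is an endpoint of a list interval, so the program has polynomial size. Every choice of disjoint list intervals gives a feasible solution. Summing (2) over $I$ gives $\sum_j\sum_{J\ni t}x_j(J)\le1$.

### 4.2 Rounding

**Lemma 6.** Given a feasible solution and an integer $c\ge10$, we can randomly assign disjoint intervals to some of the agents, in time polynomial in $c$ and the input size, with the following guarantees. Each served agent $i$ is associated with one list interval $I$ and receives value $v_i(I)/c$. For every $i$ and $I$, this happens with probability between $(1-14/c^2)x_i(I)$ and $2x_i(I)$.

*Proof.* Put $\eta=1/c$. Divide every list interval into $c$ half-open *slices* of equal value to its agent. Slices are labelled by their parent interval and their index in it.

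The *anchor* of a nonempty slice is its left endpoint. Write $s'\to s$ if $s'$ contains the anchor of $s$. Empty slices have no anchor. If two slices intersect, one contains the anchor of the other.

For slices $s$ of $I$ and $s'$ of $J$, set $x_i(s)=x_i(I)/c$ and $x_{ij}(s,s')=x_{ij}(I,J)/c^2$. These are probability distributions with consistent marginals. For every point $t$,
$$\sum_j\sum_{s'\ni t}x_j(s')\le\eta,\qquad\sum_{j\ne i}\sum_{s'\ni t}x_{ij}(s,s')\le\eta\,x_i(s)\,\mathbf 1[t\notin s].\tag{3}$$

For slices $s,u$ of agent $i$, define
$$K_i(s,u)=\sum_{j\ne i}\sum_{s'\to s}x_{ij}(u,s'),\qquad h_i(s)=\sum_uK_i(s,u),\qquad f_i(u)=\sum_sx_i(s)K_i(s,u).$$
By (3), $K_i(s,u)\le\eta x_i(u)$. Hence $h_i(s)\le\eta$ and $f_i(u)\le\eta x_i(u)$. It follows that
$$y_i(u)=x_i(u)+x_i(u)h_i(u)-f_i(u)$$
is a probability distribution with $|y_i(u)-x_i(u)|\le\eta x_i(u)$. The two correction terms will cancel the first-order effect of resampling.

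**The procedure.** Draw slices $P_i\sim y_i$ independently. For every ordered pair $i\ne j$, draw a backup slice $B_{ij}$ for agent $i$ from the distribution $x_{ij}(\cdot,P_j)/x_j(P_j)$. The backups are independent given the $P$'s.

Say that $j$ *hits* $i$ if $j\neq i$ and $P_j\to P_i$. The *candidates* of agent $i$ are $P_i$ and all $B_{ij}$ such that $j$ hits $i$. A candidate is *clear* if no candidate of another agent contains its anchor.

1. If $P_i$ is clear, agent $i$ receives it.
2. If exactly one agent $j$ hits $i$, and $B_{ij}$ is clear, agent $i$ receives $B_{ij}$.
3. Otherwise she is unserved.

All assigned slices are clear, so they are disjoint.

**Interference from backups.** Fix a point $t$, and condition on the slices $P_l$ for $l$ in a set $C$ of agents. We use two bounds.

(i) For each $l\in C$, the probability that some $B_{kl}$ contains $t$ is at most $\eta$. It is zero if $t\in P_l$. This is the second inequality in (3).

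(ii) The probability that some candidate $B_{kl}$ with $l\notin C$ contains $t$ is at most $2\eta^2$. To see this, fix $k$ and condition also on $P_k=s$. The expected number of such candidates of $k$ is at most
$$\sum_{l\ne k}\sum_{s'\to s}\frac{y_l(s')}{x_l(s')}\sum_{u\ni t}x_{kl}(u,s')\le2\sum_{u\ni t}K_k(s,u)\le2\eta\sum_{u\ni t}x_k(u),$$
where terms with $x_l(s')=0$ are omitted. Now sum over $k$ and apply (3).

**Rule 1.** Condition on $P_i=u$. Some agent hits $i$ with probability at most $(1+\eta)h_i(u)\le h_i(u)+\eta^2$. By (i) and (ii), a backup candidate contains the anchor of $u$ with probability at most $2\eta^2$. Thus $i$ receives $u$ by rule 1 with probability at least
$$y_i(u)\big(1-h_i(u)-3\eta^2\big)\ge x_i(u)-f_i(u)-5\eta^2x_i(u).\tag{4}$$

**Rule 2.** Fix $j\ne i$ and slices $s'\to s$. The event $P_i=s$, $P_j=s'$, $B_{ij}=u$ has probability at least $(1-\eta)^2x_i(s)x_{ij}(u,s')$. Suppose this probability is positive, and condition on the event. By (3), $P_j$ is disjoint from $u$. Rule 2 can then fail only in these ways:

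- Another agent hits $i$. This has probability at most $2\eta$.
- Some $P_k$ with $k\ne i,j$ contains the anchor of $u$. This has probability at most $2\eta$.
- A backup candidate of another agent contains that anchor. By (i) and (ii) with $C=\{i,j\}$, this has probability at most $2\eta+2\eta^2\le3\eta$.

The successful events for different triples $(s,j,s')$ are disjoint. So $i$ receives $u$ by rule 2 with probability at least
$$(1-\eta)^2(1-7\eta)f_i(u)\ge f_i(u)-9\eta^2x_i(u).\tag{5}$$

Adding (4) and (5) gives the lower bound $(1-14\eta^2)x_i(u)$. For the upper bound, the probability that $u$ is a candidate of $i$ is at most
$$y_i(u)+(1+\eta)\sum_sy_i(s)K_i(s,u)\le(1+\eta)^2x_i(u)\le2x_i(u).$$
Summing over the slices of $I$ proves the lemma. ∎

### 4.3 The upper bounds in Theorem 2

Let $F$ be the number of unserved agents. By Lemma 6, $\mathbb E F\le14n/c^2$.

For finite $\rho$, optimize
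$$\Lambda=\sum_{i,I}x_i(I)v_i(I)^\rho,$$
minimizing if $\rho<0$ and maximizing if $\rho>0$. In both cases $(\Lambda/n)^{1/\rho}\ge\mathrm{OPT}/4$. Rounding the objective coefficients to rationals changes the ratios below only by a constant factor.

**The case $\rho=-\infty$.** Find the largest threshold for which the program remains feasible when all list intervals of smaller value are deleted. This threshold is at least $\mathrm{OPT}/4$. Round with $c=\lceil10\sqrt n\rceil$. With probability at least $0.86$, everyone is served and has value at least $\mathrm{OPT}/(4c)$.

**The case $\rho=-p$ with $p\ge2$.** Use the same $c$. The expected sum of $v_i(X_i)^{-p}$ over served agents is at most $2c^p\Lambda$. With probability more than $1/2$, everyone is served and this sum is at most $8c^p\Lambda$. The ratio is $O(\sqrt n)$.

**The case $\rho=-p$ with $0<p<2$.** Round with $c=\lceil10n^{p/(p+2)}\rceil$ and extend the assigned slices to cover the cake. If nobody is served, give the cake to one agent. Insert the remaining agents by Lemma 3.

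Every agent who is inserted, or who ever shares a piece, ends with value at least $1/(2n)$. The unserved agents and the sharing agents together number at most $3F$, and no other agent loses value. Since $n^p\le c^{p+2}$ and $\Lambda\ge n$,
$$\mathbb E\sum_iv_i(X_i)^{-p}\le2c^p\Lambda+\frac{42n}{c^2}(2n)^p\le170\,c^p\Lambda.$$
Markov's inequality gives ratio $O_p(c)$ with probability at least $1/2$.

**The case $0<\rho\le1$.** Round with $c=\lceil10/\sqrt\rho\rceil$. By Jensen's inequality, Lemma 6 and Bernoulli's inequality,
$$\mathbb EW_\rho\ge\big(\mathbb EW_\rho^\rho\big)^{1/\rho}\ge(1-0.14\rho)^{1/\rho}\,\frac{\mathrm{OPT}}{4c}\ge\frac{\mathrm{OPT}}{5c}.$$
Since $W_\rho\le\mathrm{OPT}$ always, the best of $O(c)$ trials has ratio $O(c)$ with probability at least $1/2$. ∎

## 5. Hardness of welfare maximization

### 5.1 A common construction

A *selection instance* has $m$ groups of $k\ge2$ options each, and a set $E$ of forbidden pairs of options from different groups. It is *satisfiable* if one can select an option from every group without selecting a forbidden pair.

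Given such an instance and an integer $c$, represent each option by its own interval of the cake, divided into $c$ *cells*. There are two kinds of agents, with the following *base valuations*.

- Each group has a *selector*, who values each of the group's $kc$ cells at $1/(kc)$, uniformly.
- For each forbidden pair, and each choice of one cell from each of its two options, there is a *checker*. She values two small intervals at $1/2$ each, one inside each chosen cell. All checker intervals are disjoint.

There are $|E|c^2$ checkers.

If the instance is satisfiable, give each selector the interval of her selected option. Every checker has an interval inside an unselected option. So all selectors obtain base value at least $1/k$, and all checkers obtain at least $1/2$.

Conversely, take any division. Call a selector *large* if her piece contains one of her cells. A selector who is not large meets at most two of her cells, so her base value is at most $1/c$. For each large selector, choose one of her cells contained in her piece, and select the option of that cell. Then:

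**(C)** Each forbidden pair among the selected options gives a distinct checker with base value zero.

### 5.2 Negative exponents

Graph 3-colouring is a selection problem with $k=3$. Write $\sigma=m+|E|$, and take $c=\sigma^a$ for a large constant integer $a$. If the instance is unsatisfiable, (C) shows that every division has a checker with value zero or a selector who is not large.

**The case $\rho=-\infty$.** Use the base valuations. The optimum is at least $1/3$ if the instance is satisfiable, and at most $1/c$ otherwise. Since $n\le\sigma c^2$, the gap $c/3$ exceeds $n^{1/2-\varepsilon}$ for large $a$.

**The case $\rho=-p$.** Put
$$R=\lceil c^{\max(1,2/p)}\rceil,\qquad t=\lceil R/c\rceil,\qquad\gamma=\min\Big(\frac12,\frac p{p+2}\Big).$$
Take $t$ disjoint copies of the construction. Append a common region of $Rc$ equal cells, and for each of these cells add an agent who values only that cell. Each selector's valuation becomes $1/R$ times her base valuation, plus $1-1/R$ times the uniform valuation on the common region.

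The number of agents satisfies $n\le2\sigma tc^2$. Hence $n=O(\sigma c^{1/\gamma})$, and also $n\le2\sigma tR^p$.

If the instance is satisfiable, give each new agent her cell and allocate the copies as above. Then
$$\sum_iv_i(X_i)^{-p}\le tm(3R)^p+2^pn=O_p(\sigma tR^p).$$

Suppose it is unsatisfiable, and take a division with positive welfare. No selector's piece contains a cell of the common region, so each selector gets at most $2/(Rc)$ from that region. Each copy has a selector who is not large, and her total value is at most $3/(Rc)$. Thus
$$\sum_iv_i(X_i)^{-p}\ge t(Rc/3)^p.$$
The welfare gap is $\Omega_p(c/\sigma^{1/p})$, which exceeds $n^{\gamma-\varepsilon}$ for large $a$.

### 5.3 Small positive exponents

We use the standard hardness of Label Cover, which follows from the PCP theorem and parallel repetition [7, 13]. For every $\delta>0$, it is NP-hard to distinguish satisfiable projection games from those in which every labelling satisfies at most a $\delta$ fraction of the constraints. The degrees and alphabet sizes are bounded in terms of $\delta$.

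As in [8], make each constraint a group whose options are its satisfying label pairs, and forbid pairs of inconsistent options. This gives constants $k$ and $D$, depending only on $\delta$, and selection instances with $|E|\le Dm$. It is NP-hard to distinguish satisfiable instances from those in which every selection without a forbidden pair covers at most $\delta m$ groups.

Assume $\varepsilon<1/2$, put $\delta=\varepsilon/4$, and let $\rho$ be sufficiently small. Set $c=\lceil\rho^{-1/2+\delta}\rceil$. Choose a rational $\lambda\in(0,1)$ such that $\beta=\lambda^\rho$ satisfies
$$(1-\delta)\rho\ln c\le\beta\le1-c^{-\rho}.$$
This is possible because $\rho\ln c\to0$ as $\rho\to0$.

Let $N=|E|c^2$ be the number of checkers. For small $\rho$,
$$\beta N\le Dm\,c^2\rho\ln c\le\delta m.$$
By taking constantly many disjoint copies of the selection instance, we may also assume $N^{1-\rho}\le\delta\beta m$.

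Append a common region. Each checker's valuation becomes $\lambda$ times her base valuation, plus $1-\lambda$ times the uniform valuation on that region. Selectors keep their base valuations. Put $V=m+\beta N\le(1+\delta)m$.

In the satisfiable case, some division has $\sum_iv_i(X_i)^\rho\ge k^{-\rho}V$.

In the other case, consider a division with $\ell$ large selectors. Their selected options contain at least $\ell-\delta m$ forbidden pairs, because deleting one option from each such pair leaves a valid selection. By (C), at least that many checkers have base value zero.

The function $z^\rho$ is subadditive and concave, so the common region adds at most $N^{1-\rho}$ to the checkers' total contribution. A selector who is not large contributes at most $c^{-\rho}\le1-\beta$. Therefore
$$\begin{aligned}
\sum_iv_i(X_i)^\rho&\le\ell+(m-\ell)(1-\beta)+\beta(N-\ell+\delta m)+N^{1-\rho}\\
&\le V-(1-2\delta)\beta m\\
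&\le V\big(1-(1-3\delta)\beta\big).
\end{aligned}$$
The welfare gap is at least
$$\frac1k\exp\Big(\frac{(1-3\delta)\beta}{\rho}\Big)\ge\frac{c^{1-4\delta}}k\ge\frac{\rho^{-1/2+3\delta}}k,$$
which exceeds $\rho^{-1/2+\varepsilon}$ for small $\rho$. This completes the proof of Theorem 2. ∎

## 6. What remains open

Theorem 1 does not determine the exact threshold for envy. Unless PPAD $\subseteq$ FP, the best multiplicative factor achievable in polynomial time lies in $[\sqrt2,2]$. Our reduction needs two gaps larger than $\alpha$ among the values $1,w,2$, so it cannot pass $\sqrt2$. We have not optimized the additive constant.
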